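# Approximating the Cutwidth and Scanwidth of Directed Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Directed cutwidth, directed pathwidth and register sufficiency ask for an ordering of a directed graph whose largest cut is small. Recursive balanced partitioning approximates them within $O(\log^{3/2} n)$. We present a randomized polynomial-time algorithm with ratio $O(\sqrt{\log n}\,(\log\log n)^5)$ for all three. Up to powers of $\log\log n$, this is the best ratio known for finding a single balanced cut. The algorithm rests on a rounding theorem: a distribution over orderings with expected cut at most $k$ at each vertex can be turned into one ordering in which every cut is $O(k(\log\log n)^4)$. We also give an $O(\log n\log\log n)$-approximation for the scanwidth of directed acyclic graphs of bounded outdegree, such as binary phylogenetic networks. The same ratio holds for DAG-width and Kelly-width.

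## 1. Introduction

Cutwidth measures how closely a graph resembles a path: the vertices are placed on a line, and one counts the edges over the most congested gap. For a directed acyclic graph (DAG), the ordering is required to be topological. Berry, Scornavacca and Weller [2] replaced the line by a tree and obtained *scanwidth*, a measure of the tree-likeness of phylogenetic networks. Algorithms parameterized by scanwidth (e.g. [3]) need a good tree as input. Holtgrefe, van Iersel and Jones [1] gave exact algorithms and heuristics for finding one, and left open whether scanwidth can be approximated efficiently.

The linear case is already a long-standing problem. It includes directed pathwidth and *register sufficiency* [4], also known as one-shot pebbling [5], which asks for the memory needed to evaluate a DAG without recomputation. The classical approach splits the graph recursively along balanced cuts [6, 7]. Each cut loses a factor $O(\sqrt{\log n})$ [8, 9], and the recursion loses another $O(\log n)$. To our knowledge, the resulting ratio $O(\log^{3/2} n)$ has remained the best for these directed problems (see [10, 11]).

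If one minimizes the *sum* of the cuts, most of the loss from the recursion can be avoided. Charikar, Hajiaghayi, Karloff and Rao [12] obtained ratio $O(\sqrt{\log n}\log\log n)$, as did Feige and Lee [13] for undirected graphs. For the *largest* cut, Bansal, Katzelnick and Schwartz [14] obtained ratio $\log^{1+o(1)}n$ for undirected cutwidth and pathwidth, and Anand [15] improved this to $O(\log n)$. As pointed out in [14], the obstacle to using min-sum methods is that controlling each cut in expectation does not control the maximum. On the negative side, constant ratios are ruled out under the Small Set Expansion hypothesis [5]. For treewidth, Bonnet [16] recently ruled them out assuming only $\mathrm P\neq\mathrm{NP}$.

This paper shows that controlling the cut at each vertex in expectation is enough, up to a power of $\log\log n$, in every directed graph.

Section 2 contains the definitions. Section 3 reduces directed pathwidth and register sufficiency to weighted directed cutwidth, and uses [12] to compute a distribution over orderings with small expected cuts. Section 4 rounds such a distribution with a loss of $O((\log\log n)^4)$ (Theorem 2). This gives our main result, an $O(\sqrt{\log n}\,(\log\log n)^5)$-approximation for directed cutwidth, the cutwidth of DAGs, directed pathwidth and register sufficiency (Theorem 3).

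Section 5 turns to tree-like parameters. It answers the question of [1] for DAGs of bounded outdegree, with ratio $O(\log n\log\log n)$. It also improves the $O(\log^{3/2}n)$ ratio of Kintali, Kothari and Kumar [10] for DAG-width and Kelly-width to the same bound. Section 6 lists what remains open.

## 2. Preliminaries

Throughout, $G=(V,E,w)$ is a directed graph on $n$ vertices without loops or parallel arcs. Each weight $w(e)$ is a positive integer or $\infty$, with $\infty\cdot0=0$. We assume that $n$ exceeds a suitable constant. We write $t_+=\max\{t,0\}$, and $x(X)=\sum_{v\in X}x(v)$ for $x\in\mathbb R^V$. Probability distributions on subsets of $V$ are regarded as vectors in $\mathbb R^V$.

For $D,X\subseteq V$, let $\delta_D(X)$ be the total weight of the arcs from $D\cap X$ to $D\setminus X$, and let $\delta=\delta_V$. This quantity is nondecreasing in $D$, and $\delta_D(X\cup X')\le\delta_D(X)+\delta_D(X')$.

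### 2.1. Cutwidth and scanwidth

A *layout* $\pi$ is a total ordering of $V$. Its *prefixes* are the sets $\pi_{<v}$ of vertices before $v$ and $\pi_{\le v}=\pi_{<v}\cup\{v\}$.

**Definition 1 (Cutwidth).** The *cutwidth* of a layout is the maximum of $\delta(Y)$ over its prefixes $Y$. The minimum over all layouts is denoted by $\mathrm{cw}(G)$.

We assume $1\le\mathrm{cw}(G)<\infty$, since the other cases are settled by topological sorting. For an unweighted DAG $H$, let $\widehat H$ be obtained by giving each arc weight 1 and adding its reverse with weight $\infty$, as in [7]. The layouts of $\widehat H$ with finite cutwidth are the topological orderings of $H$. Thus $\mathrm{cw}(\widehat H)$ is the cutwidth of the DAG $H$ as defined in [1], where orderings are written in the opposite direction.

**Definition 2 (Scanwidth).** A *tree extension* of a weakly connected DAG $H$ is a rooted tree $\Gamma$ on $V(H)$ in which the tail of every arc is an ancestor of its head. Let $\Gamma_v$ be the vertex set of the subtree rooted at $v$. The *scanwidth* of $\Gamma$ is the largest number of arcs entering a set $\Gamma_v$. The minimum over all $\Gamma$ is denoted by $\mathrm{sw}(H)$.

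A topological ordering of cutwidth $c$ can be converted in polynomial time into a tree extension of scanwidth at most $c$ [1, 2].

### 2.2. Ordered partitions

An *ordered partition* of $D\subseteq V$ is a sequence $(D_1,\dots,D_r)$ of disjoint, possibly empty sets with union $D$. An arc from $D_i$ to $D_j$ is *forward* if $i<j$ and *backward* if $i>j$. The *width* is $\max_i\delta_D(D_1\cup\dots\cup D_i)$. Intersecting all parts with a subset of $D$ gives the *trace* on that subset, whose width is no larger.

Our algorithms *refine* a set. They repeatedly replace a current part by an ordered partition of that part, and discard empty parts. In such a step, every vertex of the replaced part *pays* the width of the ordered partition used.

**Lemma 1.** *If $V$ is refined into singletons and every vertex pays at most $P$ in total, then the resulting layout has cutwidth at most $2P$.*

*Proof.* Let $ab$ be an arc leaving $\pi_{\le v}$. Consider the first step after which $a,v,b$ are not all in one part. It creates parts with $a\in D_i$, $v\in D_j$ and $b\in D_l$, where $i\le j\le l$ and $i<l$. So $ab$ leaves $D_1\cup\dots\cup D_{j-1}$ or $D_1\cup\dots\cup D_j$. The arcs assigned to this step therefore weigh at most twice what $v$ pays for it. ∎

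### 2.3. Fractional layouts

**Definition 3 (Fractional layout).** A *fractional layout* is a finite multiset $\Pi$ of layouts of finite cutwidth. Draw $\pi$ uniformly from $\Pi$, and let $Y_v$ be $\pi_{<v}$ or $\pi_{\le v}$ with equal probability. The *load* of $v$ in $D\subseteq V$ is
$$\mathrm{load}_v(D)=\mathbb E\,\delta_D(Y_v).$$
The *width* of $\Pi$ is $\max_v\mathrm{load}_v(V)$.

Loads are nondecreasing in $D$. A fractional layout of small width may consist entirely of layouts of large cutwidth, because different layouts may be congested at different vertices.

## 3. Reductions

### 3.1. Vertex separation

The *vertex separation* of an ordering of a directed graph $H$ is the maximum, over its prefixes $Y$, of the number of vertices in $Y$ with an out-neighbour outside $Y$. Its minimum is the directed pathwidth of $H$ [17]. If $H$ is a DAG, minimizing it over topological orderings is the register sufficiency problem, up to an additive constant that depends on conventions [5].

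Let $H^*$ have two vertices $u^0,u^1$ for each $u\in V(H)$, with an arc $u^0u^1$ of weight 1 and an arc $u^1u^0$ of weight $\infty$. For each arc $uv$ of $H$, add an arc $u^1v^0$ of weight $\infty$.

**Lemma 2.** *An ordering of $H$ with vertex separation $c$ gives a layout of $H^*$ of cutwidth at most $c+1$. A layout of $H^*$ of finite cutwidth $c$ gives an ordering with vertex separation at most $c$. The same holds for topological orderings if we also add an arc $v^0u^0$ of weight $\infty$ for each arc $uv$ of $H$.*

*Proof.* Given an ordering, list the vertices $u^0$ in that order. Insert $u^1$ as soon as $u^0$ and all $v^0$ with $uv\in E(H)$ have appeared. Apart from the most recently listed vertex, every $u$ whose arc $u^0u^1$ is cut is counted by the preceding prefix of the ordering.

Conversely, order $V(H)$ by the positions of the vertices $u^0$. If $u$ is at or before $z$ and has an out-neighbour after $z$, then $u^0u^1$ leaves the prefix ending at $z^0$. The additional arcs say exactly that the ordering is topological. ∎

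### 3.2. Computing a fractional layout

We use the following result on the storage-time product, with unit execution times.

**Theorem 1 (Charikar, Hajiaghayi, Karloff and Rao [12]).** *Given an $N$-vertex DAG with nonnegative arc weights, one can find in randomized polynomial time a topological ordering that minimizes $\sum_{uv}w(uv)(\mathrm{pos}(v)-\mathrm{pos}(u))$ within a factor $O(\sqrt{\log N}\log\log N)$.*

This objective is the sum, over all gaps of the ordering, of the weight crossing the gap.

**Lemma 3.** *A fractional layout of width $O(\sqrt{\log n}\log\log n)\cdot\mathrm{cw}(G)$ can be computed in randomized polynomial time.*

*Proof.* Let $\tau$ be the least integer such that the arcs heavier than $\tau$ form a DAG. Then $\tau\le\mathrm{cw}(G)\le n^2\tau$. Replace weights above $n^2\tau$ by $\infty$, and round the others up to multiples of $\tau/n^2$. This at most doubles the optimum. After rescaling, the total finite weight $W$ is polynomial in $n$.

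Put $\ell_\pi(v)=\frac12(\delta(\pi_{<v})+\delta(\pi_{\le v}))$ and $\alpha=\sqrt{\log n}\log\log n$.

*Claim:* For any distribution $p$ on $V$, we can find a layout $\pi$ of finite cutwidth with $\sum_vp(v)\ell_\pi(v)=O(\alpha)\,\mathrm{cw}(G)$.

Let $M=W+n$. We construct a DAG with $N=O(M)$ vertices, in which all unspecified weights are zero.

- For each $v\in V$, take a directed path $P_v$ on $\lfloor Mp(v)\rfloor+1$ vertices.
- For each arc $e=ab$ of finite weight, take a new arc $s_et_e$ of weight $w(e)$. Add arcs from $s_e$ to the start of $P_a$ and from the end of $P_b$ to $t_e$.
- For each arc $ab$ of infinite weight, add an arc from the end of $P_b$ to the start of $P_a$.

Arrange the paths according to an optimal layout of $G$. If $a$ precedes $b$, put $s_e$ just before $P_a$ and $t_e$ just after $P_b$. Otherwise put $s_e,t_e$ consecutively just before $P_a$. Arcs of the first kind contribute at most $2\,\mathrm{cw}(G)$ to each gap, and arcs of the second kind cross one gap each. The optimum is thus at most $2N\,\mathrm{cw}(G)+W=O(M\,\mathrm{cw}(G))$.

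Apply Theorem 1. In each $P_v$, choose the vertex $z_v$ that is followed by the lightest gap. Let $\pi$ order $V$ by the positions of the $z_v$. No infinite arc leaves a prefix of $\pi$. If $e=ab$ leaves $\pi_{<v}$ or $\pi_{\le v}$, then $s_e<z_a\le z_v\le z_b<t_e$, so $s_et_e$ crosses the gap after $z_v$. Hence $\sum_v|P_v|\,\ell_\pi(v)=O(\alpha M)\,\mathrm{cw}(G)$, which proves the claim.

Now run the multiplicative weights method [18] with the vertices as experts and gains $\ell_\pi(v)\in[0,W]$, answering each distribution with the claim. After $O(W^2\log n)$ rounds, the average gain of every vertex is at most $O(\alpha)\,\mathrm{cw}(G)+1$. The layouts produced form $\Pi$. ∎

## 4. Rounding a fractional layout

In this section we fix a fractional layout $\Pi$ of width at most $k$, where $k>0$. All prefixes are prefixes of layouts in $\Pi$.

As the part containing $v$ shrinks, the load of $v$ in that part decreases, by at most $k$ in total. We would like to charge the payments of $v$ to this decrease. When the load does not decrease, we record instead a flow that crosses the random cut $Y_v$. Such a flow can be doubled by a cheap refinement, unless that refinement lowers the load. Since the flow across $Y_v$ cannot exceed $k$ in expectation, doubling cannot go on forever.

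### 4.1. Demands

A *demand* is a vector $x\in\mathbb Q^V$ with $x(V)=0$. Its *value* is $\|x\|=\sum_vx(v)_+$. It is *routable in $U$* if some flow in $G[U]$ with capacities $w$ has net outflow $x(v)$ at every vertex $v$.

**Definition 4 (Visibility).** The *visibility* of a demand $x$ at $v$ is $\mathrm{vis}_v(x)=\mathbb E\,[x(Y_v)_+]$.

If $x$ is routable in $U$, then $x(Y)\le\delta_U(Y)$ for every $Y$. Hence $\mathrm{vis}_v(x)\le k$.

**Lemma 4 (Doubling).** *Let $x$ be routable in $U$. In polynomial time we can find an ordered partition of $U$ of width at most $2\|x\|$, and for each part $U'$ a demand $x'$ routable in $U'$, such that $\|x'\|\le2\|x\|$ and, for all $v$,*
$$\mathrm{vis}_v(x')\ge2\,\mathrm{vis}_v(x)-2\big(\mathrm{load}_v(U)-\mathrm{load}_v(U')\big).$$

*Proof.* Replace each arc $e$ of $G[U]$ by two copies of capacity $w(e)$, with costs 0 and 1. Route $2x$ at minimum cost, and let $h(e)\le2w(e)$ be the total flow on the two copies. By complementary slackness there are potentials $p$ such that a copy of $ab$ of cost $\gamma$ is full if $p(a)-p(b)>\gamma$ and empty if $p(a)-p(b)<\gamma$.

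Partition $U$ into the level sets of $p$, in decreasing order. Then $h\ge w$ on forward arcs, $h=0$ on backward arcs, and $h\le w$ inside each part. For a union $X$ of initial parts we get $\delta_U(X)\le2x(X)\le2\|x\|$.

Let $x'$ be the net outflow of the restriction of $h$ to $G[U']$. It is routable in $U'$. Decompose $h$ into cycles and into paths of total value $2\|x\|$. As no backward arc is used, each cycle stays in one part, and each path meets $U'$ in at most one subpath. So $\|x'\|\le2\|x\|$.

Finally, for a prefix $Y$, the net flow $2x(Y)$ out of $Y$ is at most $x'(Y)+2(\delta_U(Y)-\delta_{U'}(Y))$. The second term is nonnegative, so we may take positive parts and then expectations. ∎

We cannot afford to double many demands. The next lemma shows that a small sample serves all vertices at once, with a sample size that does not depend on $n$.

**Lemma 5 (Sampling).** *Let an explicit distribution on demands $x$ of value at most $c$ be given, and let $q\ge1$. In expected polynomial time we can find $x_1,\dots,x_q$ in its support such that, for every $v\in V$,*
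$$\frac1q\sum_{t=1}^q\mathrm{vis}_v(x_t)\ge\mathbb E_x\,\mathrm{vis}_v(x)-\frac{6c}{\sqrt q}.$$

*Proof.* We use the Dvoretzky–Kiefer–Wolfowitz inequality [19]. It states that the empirical distribution function of $q$ independent samples deviates somewhere by more than $s$ with probability at most $2e^{-2qs^2}$. The expected maximum deviation is therefore at most $\frac{3}{2\sqrt q}$.

The same bound holds for the average of $q$ independent copies of a random nondecreasing function $F:\{0,\dots,n\}\to[0,1]$. Indeed, draw for each copy a number in $\{0,\dots,n+1\}$ with distribution function $F$, and apply Jensen's inequality to this extra randomness.

Draw $x_1,\dots,x_q$ independently, and fix $\pi\in\Pi$. Along the prefixes of $\pi$, the function $Y\mapsto x(Y)_+$ starts at 0, and its total increase and total decrease are each at most $c$. So it is a difference of two nondecreasing functions with values in $[0,c]$. Consequently
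$$R_\pi=\max_{Y\text{ prefix of }\pi}\Big|\frac1q\sum_tx_t(Y)_+-\mathbb E_x\,x(Y)_+\Big|$$
has expectation at most $3c/\sqrt q$. With probability at least $1/2$, the average of $R_\pi$ over $\Pi$ is at most $6c/\sqrt q$. This average bounds the error at every vertex. We repeat until the bound holds. ∎

### 4.2. Splitting a part

We now produce the initial demands. Fix $D\subseteq V$, a distribution $\mu$ on $D$ and a number $c>0$. Let $\mathcal K$ be the polytope of distributions $\lambda$ on $D$ for which both $c(\mu-\lambda)$ and $c(\lambda-\mu)$ are routable in $D$. It contains $\mu$. By averaging two flows, $\frac c2(\lambda-\nu)$ is routable in $D$ for all $\lambda,\nu\in\mathcal K$.

**Lemma 6.** *Given $Z\subseteq D$, we can find in polynomial time either a member of $\mathcal K$ supported on $Z$, or sets $X^-,X^+\subseteq D$ that cover $Z$ and satisfy*
$$\delta_D(X^-)+\delta_D(D\setminus X^+)<c\,\big(1-\mu(X^-)-\mu(X^+)\big).\tag{1}$$

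*Proof.* Take two copies of $G[D]$. Join a source to each $u$ in the first copy, and each $u$ in the second copy to a sink, with capacity $c\mu(u)$. Join the first copy of each $z\in Z$ to its second copy with infinite capacity.

If there is a flow of value $c$, its values on these last arcs form $c\lambda$ for some $\lambda\in\mathcal K$. Otherwise take a cut of capacity less than $c$. Let its source side be $D\setminus X^+$ in the first copy and $X^-$ in the second. It cuts no infinite arc, so $Z\subseteq X^-\cup X^+$. The bound on its capacity is (1). ∎

For distributions $\lambda,\nu$, define
$$\kappa(\lambda,\nu)=\mathbb E_\pi\max_{Y\text{ prefix of }\pi}|\lambda(Y)-\nu(Y)|.$$
This satisfies the triangle inequality.

**Lemma 7.** $\sum_v\lambda(v)\,\mathbb E\,|\lambda(Y_v)-\nu(Y_v)|\ge\kappa(\lambda,\nu)^2/4$.

*Proof.* Fix $\pi$, and let $Y$ attain the maximum $m$ in the definition of $\kappa$. Suppose that $\lambda(Y)-\nu(Y)=m$. For $v\in Y$ put $t_v=\lambda(Y\setminus\pi_{\le v})$, so that $\lambda(\pi_{\le v})-\nu(\pi_{\le v})\ge m-t_v$. The intervals $[t_v,t_v+\lambda(v))$ partition $[0,\lambda(Y))$, which contains $[0,m)$. Hence
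$$\sum_{v\in Y}\lambda(v)(m-t_v)_+\ge\int_0^m(m-t)\,dt=m^2/2.$$
If $\nu(Y)-\lambda(Y)=m$, argue in the same way with $v\notin Y$, the prefixes $\pi_{<v}$, and $t_v=\lambda(\pi_{<v}\setminus Y)$. In either case $Y_v$ is the relevant prefix with probability $1/2$. Now average over $\pi$ and use Jensen's inequality. ∎

Put $\theta=2^{-15}$ and $K=16k\lceil64\ln n\rceil$.

**Lemma 8 (Splitting).** *Suppose that $\mu(v)\le1/2$ for all $v$. In expected polynomial time we can find $\eta\in(0,1]$ and an ordered partition $(D^-,D^0,D^+)$ of $D$ of width at most $24\eta c$, with $\mu(D^-),\mu(D^+)\le1-\eta$. Unless the* core *$D^0$ is empty, we also find one of the following.*

*(a) A distribution on demands $x$ that are routable in $D$ and have value at most $c$, such that $\mathbb E_x\,\mathrm{vis}_v(x)\ge\theta c$ for all $v\in D^0$.*

*(b) An ordered partition $\mathcal C$ of $D$ whose forward arcs have total weight at most $K$, such that $\mathrm{load}_v(D)-\mathrm{load}_v(C_v)\ge\theta c$ for all $v\in D^0$. Here $C_v$ is the part containing $v$.*

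*Proof.* Call $X\subseteq D$ *sparse* if $\eta=\min\{\mu(X),1-\mu(X)\}$ is positive and $\delta_D(X)\le24\eta c$. Whenever we encounter a sparse set, we return $(X,\emptyset,D\setminus X)$.

If a set $Z$ supports no member of $\mathcal K$, Lemma 6 gives the ordered partition
$$\big(X^-,\;D\setminus(X^-\cup X^+),\;X^+\setminus X^-\big).$$
By (1) it meets the requirements on width and measure, with $\eta=1-\mu(X^-)-\mu(X^+)$. Its core avoids $Z$. We say that it *cuts off* $Z$.

*Claim 1:* If we know some $\nu\in\mathcal K$ with $\kappa(\nu,\mu)\ge1/16$, then we can obtain outcome (a).

For $\lambda\in\mathcal K$, choose $\xi_\lambda\in\{\mu,\nu\}$ with $\kappa(\lambda,\xi_\lambda)\ge1/32$. Let $g_\lambda(v)$ be $\mathbb E\,|\lambda(Y_v)-\xi_\lambda(Y_v)|$, rounded down to a multiple of $2^{-13}$. Lemma 7 gives $\langle\lambda,g_\lambda\rangle>2^{-13}$.

Consider the system consisting of $\lambda\in\mathcal K$ and $\langle\lambda,g_{\lambda'}\rangle\le2^{-13}$ for all $\lambda'\in\mathcal K$. It is infeasible, and we can find a violated constraint for any given point. The ellipsoid method [20] thus finds polynomially many $\lambda_t$ whose constraints are already infeasible over $\mathcal K$. By linear programming duality we can compute a convex combination $g=\sum_tp_tg_{\lambda_t}$ with $\langle\lambda,g\rangle>2^{-13}$ for all $\lambda\in\mathcal K$.

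The set $\{v\in D:g(v)\le2^{-13}\}$ supports no member of $\mathcal K$, so we cut it off. Choose $t$ with probability $p_t$, and let $x=\pm\frac c2(\lambda_t-\xi_{\lambda_t})$ with a uniformly random sign. For $v$ in the core, $\mathbb E_x\,\mathrm{vis}_v(x)\ge\frac c4g(v)\ge\theta c$. This proves Claim 1.

Call a prefix $Y$ *balanced* if $1/8\le\mu(Y)\le7/8$.

*Claim 2:* Fix $\pi$ and a distribution $\lambda$ with $|\lambda(Y)-\mu(Y)|\le1/8$ for all prefixes $Y$ of $\pi$. If $v$ is drawn from $\lambda$, then $Y_v$ is balanced with probability at least $1/4$, conditional on $\pi$.

With probability at least $1/2$, we have $\lambda(\pi_{\le v})\ge1/4$ and $\lambda(\pi_{<v})\le3/4$. Then $\mu(\pi_{\le v})\ge1/8$ and $\mu(\pi_{<v})\le7/8$. Since $\mu(v)\le1/2$, one of these two prefixes is balanced. This proves Claim 2.

Let $M_\pi$ be a balanced prefix of $\pi$ that minimizes $\delta_D$. Claim 2 with $\lambda=\mu$ shows that it exists and that
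$$\mathbb E_\pi\,\delta_D(M_\pi)\le4\sum_v\mu(v)\,\mathrm{load}_v(D)\le4k.\tag{2}$$
Define
$$Z=\{v\in D:\Pr[Y_v\text{ is balanced}]<1/8\},$$
$$B_v=\{u\in D:\Pr[M_\pi\text{ separates }u\text{ and }v]\le1/16\}\qquad(v\in D).$$

Every distribution $\nu$ supported on one of these sets has $\kappa(\nu,\mu)\ge1/16$. For $Z$, suppose otherwise. By Markov's inequality, Claim 2 then applies to $\nu$ for at least half of the layouts, which contradicts the definition of $Z$. For $B_v$, let $I$ be the indicator of $v\in M_\pi$. Then $\mathbb E\,|\nu(M_\pi)-I|\le1/16$, while always $|\mu(M_\pi)-I|\ge1/8$.

Apply Lemma 6 to $Z$ and to every $B_v$. By Claim 1 we may assume that none of them supports a member of $\mathcal K$.

*Claim 3:* Let $v\in D$ and let $Y$ be a balanced prefix. Either we find a sparse set, or $\delta_{D\setminus B_v}(Y)\ge c$.

Take the sets $X^-,X^+$ that cover $B_v$. By (1), $X^-$ is sparse if $\mu(X^-)\ge1/24$, and $D\setminus X^+$ is sparse if $\mu(X^+)\ge1/24$. Otherwise the set $Y'=((Y\cap D)\setminus X^+)\cup X^-$ has measure in $[1/12,11/12]$. It is sparse unless $\delta_D(Y')>2c$. An arc of $G[D]$ leaving $Y'$ either leaves $X^-$, or enters $X^+$, or leaves $Y$ and has both ends outside $X^-\cup X^+$. The first two kinds weigh less than $c$ together. This proves Claim 3.

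We test Claim 3 for all $v$ and $Y$, and may assume that no sparse set is found. Now sample $r=\lceil64\ln n\rceil$ sets $M_\pi$ independently. A pair $u,v$ with $u\notin B_v$ remains unseparated with probability at most $n^{-4}$. By (2), the values $\delta_D(M_\pi)$ sum to more than $16kr=K$ with probability at most $1/4$. Repeat until all such pairs are separated and the sum is at most $K$.

Let $\mathcal C$ group the vertices of $D$ by their membership in the sampled sets, ordered lexicographically with members first. Each forward arc leaves a sampled set, so the forward arcs weigh at most $K$. Moreover $C_v\subseteq B_v$. For $v\notin Z$, Claim 3 gives
$$\mathrm{load}_v(D)-\mathrm{load}_v(C_v)\ge\mathrm{load}_v(D\setminus B_v)\ge c/8.$$
Cutting off $Z$ yields outcome (b). ∎

### 4.3. The rounding algorithm

Let $c_i=2^ik/\lceil\ln n\rceil$, and let $J$ be the least nonnegative integer with $\theta c_J/2>(J+2)k$. Then $J=O(\log\log n)$ and $c_J=O(Jk)$. Put
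$$\varepsilon=\frac{\theta}{2J+2},\qquad q=\lceil36/\varepsilon^2\rceil=O(J^2).$$
With this $q$, the error in Lemma 5 is at most $\varepsilon c$.

**Definition 5 (Certificate).** Let $\emptyset\ne D'\subseteq D$ and $0\le i\le J$. A *level-$i$ certificate for $D'$ in $D$* is a list of $q$ pairs $(U_t,x_t)$, where $D'\subseteq U_t\subseteq D$, the demand $x_t$ is routable in $U_t$, and $\|x_t\|\le c_i$. For all $v\in D'$ it must satisfy
$$(i+1)\big(\mathrm{load}_v(D)-\mathrm{load}_v(D')\big)+\frac1q\sum_t\mathrm{vis}_v(x_t)\ \ge\ \big(\theta-(i+1)\varepsilon\big)c_i.\tag{3}$$

No level-$J$ certificate exists, because the left side of (3) is then at most $(J+2)k$ and the right side is $\theta c_J/2$.

It is important that $U_t$ may be larger than $D'$. A flow may enter and leave $D'$ many times, so restricting it to $D'$ could increase its value. We therefore double each demand in its own set $U_t$, and use only the trace of the resulting partition.

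**Lemma 9.** *There is $B=O(\log\log n)$ such that any $D\subseteq V$ can be refined in expected polynomial time as follows. Each final part $D'$ receives a level $i<J$. It has a level-$i$ certificate in $D$, or it is a singleton and $i=0$. Its vertices pay at most $Bc_i+24c_0\ln(|D|/|D'|)$.*

*Proof.* Apply Lemma 8 with the uniform distribution and $c=c_0$. Repeat on the two outer parts, stopping at singletons. A vertex in an outer part pays at most $24\eta c_0$, and its part shrinks by a factor of at most $1-\eta\le e^{-\eta}$. These payments sum to at most the logarithmic term. A vertex that enters a core pays at most $24c_0$ for that step.

It remains to treat a nonempty core obtained with $c=c_i$, initially with $i=0$. Both outcomes imply $\theta c_i\le k$, so $i<J$.

In outcome (a), Lemma 5 gives a level-$i$ certificate for the core. Each $U_t$ is the set to which Lemma 8 was applied.

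In outcome (b), we want to split the core by $\mathcal C$, which may be too expensive to do at once. For a current part $S$ of the core, let $\omega(S)\le K$ be the weight of the forward arcs of $\mathcal C$ inside $S$.

- If $\omega(S)\le c_i$, refine $S$ by the trace of $\mathcal C$, at a payment of at most $c_i$. The load of each vertex is then at least $\theta c_i$ below its load in $D$. So $q$ copies of $(D,0)$ form a level-$i$ certificate for each new part.
- If $\omega(S)>c_i$, pick one of these arcs with probability proportional to its weight, and pick one of its two ends uniformly. Apply Lemma 8 to $S$ with this distribution $\mu$ and $c=c_{i+1}$. An outer part $S'$ has $\omega(S')\le\mu(S')\,\omega(S)\le e^{-\eta}\omega(S)$, and we continue on it with the same $\mathcal C$ and $i$. For the new core we abandon $\mathcal C$, and treat it as a core obtained with $c_{i+1}$.

For a fixed vertex and a fixed $i$, the values $\eta$ of all but the last of these applications sum to at most $\ln(K/c_0)$. So the vertex pays at most $24c_{i+1}(\ln(K/c_0)+1)+c_i$ at level $i$. We have $K/c_0=O(\log^2n)$, and the $c_i$ grow geometrically. This gives the bound $Bc_i$.

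Every application of Lemma 8 splits a part properly or turns it into a core of a new level. Hence there are $O(nJ)$ applications. ∎

We call the procedure of Lemma 9 $\mathtt{Refine}(0,D)$. To *double* a part with a certificate, apply Lemma 4 to each of its pairs $(U_t,x_t)$, and refine the part by the $q$ traces in turn. Each resulting part lies in one part $U'_t$ of each $U_t$, and it *inherits* the $q$ pairs $(U'_t,x'_t)$.

Algorithm 1 combines two doubled certificates and samples from their union. This follows the merge-and-reduce pattern of streaming algorithms (see e.g. [21]).

> **Algorithm 1:** $\mathtt{Refine}(j+1,D)$, for $0\le j<J$.
>
> 1. Run $\mathtt{Refine}(j,D)$.
> 2. Double every resulting part that has level $j$ and is not a singleton.
> 3. On each part $D_1$ created in step 2, run $\mathtt{Refine}(j,D_1)$.
> 4. Double every part from step 3 that has level $j$ and is not a singleton.
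> 5. For each part $D_2\subseteq D_1$ created in step 4, take the $2q$ pairs inherited by $D_1$ and $D_2$. Select $q$ of them with Lemma 5, and give $D_2$ level $j+1$.
> 6. Give level $j+1$ to the remaining singletons of level $j$.

**Lemma 10.** *Let $0\le j\le J$ and $A=B+2q$. Each final part $D'$ of $\mathtt{Refine}(j,D)$ has a level $i$ with $j\le i\le J$. It has a level-$i$ certificate in $D$, or it is a singleton and $i=j$. Its vertices pay at most*
$$jAc_j+Bc_i+24c_0\ln(|D|/|D'|).$$

*Proof.* The case $j=0$ is Lemma 9. Assume the statement for $j$, and consider $\mathtt{Refine}(j+1,D)$.

*Certificates:* Parts that receive a level above $j$ in step 1 or 3 keep their certificates. Here we use that a certificate in $D_1$ is also a certificate in $D$.

For a part $D_2$ of step 5 and $v\in D_2$, put
$$\Delta_1=\mathrm{load}_v(D)-\mathrm{load}_v(D_1),\qquad\Delta_2=\mathrm{load}_v(D_1)-\mathrm{load}_v(D_2).$$
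Let $s_1$ and $s_2$ be the average visibilities at $v$ of the demands inherited by $D_1$ and by $D_2$.

In step 2 we have $D_1\subseteq U'_t\subseteq U_t\subseteq D$, so $\mathrm{load}_v(U_t)-\mathrm{load}_v(U'_t)\le\Delta_1$. The load difference in (3) for the certificate being doubled is also at most $\Delta_1$. Multiplying (3) by two and applying Lemma 4 gives
$$2(j+2)\Delta_1+s_1\ge\big(\theta-(j+1)\varepsilon\big)c_{j+1}.$$
The same argument inside $D_1$ gives this inequality for $\Delta_2$ and $s_2$. The average of the two is
$$(j+2)\big(\mathrm{load}_v(D)-\mathrm{load}_v(D_2)\big)+\frac{s_1+s_2}2\ge\big(\theta-(j+1)\varepsilon\big)c_{j+1}.$$
All $2q$ demands have value at most $c_{j+1}$, and their sets lie between $D_2$ and $D$. Applying Lemma 5 to the uniform distribution on them loses at most $\varepsilon c_{j+1}$. This yields (3) at level $j+1$.

*Payments:* A vertex takes part in at most two recursive calls and two doublings. Each doubling costs at most $2qc_j$. If there is a second call, then the first ended at level $j$. The logarithmic terms telescope, and the remaining payment is at most
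$$2jAc_j+(B+4q)c_j+Bc_i\le(j+1)Ac_{j+1}+Bc_i.\qquad∎$$

**Theorem 2.** *Given a fractional layout of $G$ of width $k$, we can find a layout of cutwidth $O(k(\log\log n)^4)$ in expected polynomial time.*

*Proof.* *Correctness:* Run $\mathtt{Refine}(J,V)$. No level-$J$ certificate exists, so all final parts are singletons. By Lemma 10, every vertex pays at most $(JA+B)c_J+24k$. Since $J=O(\log\log n)$, $A=O((\log\log n)^2)$ and $c_J=O(Jk)$, this is $O(k(\log\log n)^4)$. Lemma 1 gives the bound.

*Time complexity:* Each vertex takes part in $O(2^J)$ calls of $\mathtt{Refine}$, which is polylogarithmic in $n$. Every nonzero demand originates in Lemma 8, whose input $(D,\mu,c)$ has polynomial size. Lemma 4 preserves the common denominator of a demand, by the integrality of minimum-cost flows. Hence all numbers have polynomial length, and all steps take expected polynomial time. ∎

**Theorem 3.** *Weighted directed cutwidth, the cutwidth of DAGs, directed pathwidth and register sufficiency can be approximated within $O(\sqrt{\log n}\,(\log\log n)^5)$ in randomized polynomial time. In each case the algorithm returns an ordering.*

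*Proof.* Apply Theorem 2 to the fractional layout of Lemma 3. For the other three problems, use $\widehat H$ or Lemma 2. Instances with optimum 0 are solved by topological sorting. ∎

## 5. Tree-like parameters

The cutwidth of a DAG of bounded degree can exceed its scanwidth by a logarithmic factor. To avoid paying both this factor and the approximation ratio, we compare our layout directly with the size of balanced cuts.

### 5.1. Layouts from balanced cuts

**Definition 6 (Balanced cut number).** Let $\mathrm{bal}(G)$ be the least $b$ such that every $D\subseteq V$ with $|D|\ge2$ has a subset $X$ with $|D|/16\le|X|\le15|D|/16$ and $\delta_D(X)\le b$.

The next proof combines known techniques. It uses region growing [6, 22], Seymour's doubly exponential size scales [23], and the carving of out-balls and in-balls from directed low-diameter decompositions [24, 25]. Letting a part pay in proportion to the logarithm of its shrinkage is the idea of [14].

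**Theorem 4.** *A layout of cutwidth $O(\mathrm{bal}(G)\log n\log\log n)$ can be found in polynomial time.*

*Proof.* We refine any $D$ with $|D|\ge2$ into proper subsets, such that the vertices of each part $D'$ pay $O(\mathrm{bal}(G)\log\log n)\cdot\ln(|D|/|D'|)$. Recursion and Lemma 1 then prove the theorem.

*The metric.* Let $\gamma=1/18$. By linear programming, minimize $\sum_{e\in E(G[D])}w(e)d(e)$ over functions $d:D\times D\to[0,1]$ that vanish on the diagonal and on infinite arcs, satisfy the directed triangle inequality, and have average value at least $\gamma$. For a set $X$ as in Definition 6, the indicator of $X\times(D\setminus X)$ is feasible. Let $b$ be the larger of 1 and the optimum. Since $G$ has a cycle, $\mathrm{bal}(G)\ge1$, and so $b\le\mathrm{bal}(G)$.

*The first cut.* Let $F(v)$ be the average of $d(v,u)$ over $u\in D$. Then $F(u)-F(v)\le d(u,v)$. So for some threshold $t\in[\gamma/4,\gamma/2]$, the set $R_0=\{v:F(v)>t\}$ has $\delta_D(R_0)\le4b/\gamma$. Refine $D$ into $(R_0,D\setminus R_0)$. The average of $F$ is at least $\gamma$, so $|D\setminus R_0|\le(1-\gamma/2)|D|$. This part is finished.

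Put $r_0=\gamma/8$ and $\beta=1-\gamma/8$. For $v\in R_0$, the out-ball $\{u:d(v,u)\le r_0\}$ has at most $\beta|D|$ vertices. Choose $L=\Theta(\log\log n)$ with $\beta^{2^L}n<1$. Define the radii
$$r_{i+1}=r_i-\frac{r_0}3\Big(\frac1L+2^{-i}\Big)\qquad(0\le i<L),$$
which are all positive.

*The invariant.* We construct sets $R_0\supseteq R_1\supseteq\dots\supseteq R_L$. For each $v\in R_i$, the ball of radius $r_i$ around $v$ will contain at most $\beta^{2^i}|D|$ vertices of $R_i$. We use out-balls for even $i$, and in-balls $\{u:d(u,v)\le r_i\}$ for odd $i$. In particular, $R_L$ is empty.

*Step $i$.* Suppose that $i$ is even. Consider the in-balls of radius $r_{i+1}$ with centre in $R_i$ that contain more than $\beta^{2^{i+1}}|D|$ vertices of $R_i$. The greedy algorithm finds a set $S\subseteq R_i$ that meets them all, with $|S|\le1+\beta^{-2^{i+1}}\ln n$. For each $s\in S$ in turn, remove from the current remainder of $R_i$ an out-ball around $s$ with radius in $[r_{i+1},r_i]$. Place the removed set before the remainder.

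Let $R_{i+1}$ be the final remainder. The centre of every large in-ball has been removed, so the invariant holds for $i+1$. Each removed set has at most $\beta^{2^i}|D|$ vertices. For odd $i$, exchange the two kinds of balls and place the removed sets after the remainder.

To choose the radius $\rho$ for $s$, consider
$$f(\rho)=\frac b{|S|}+\sum_{uv}w(uv)\min\{d(u,v),(\rho-d(s,u))_+\},$$
where the sum is over the arcs inside the current remainder. This function is continuous and piecewise linear, with values between $b/|S|$ and $b+b/|S|$. Its right derivative is at least the weight of the arcs leaving the ball. So for some $\rho\in[r_{i+1},r_i]$, that weight is at most $f(\rho)\ln(|S|+1)/(r_i-r_{i+1})$.

An arc contributes to $f(\rho)$ only if its tail is removed. Hence the values $f(\rho)$ sum to at most $2b$ over all $s\in S$. The ordered partition of step $i$ therefore has width
$$O\Big(b\cdot\frac{2^i+L}{1/L+2^{-i}}\Big)=O(bL2^i).$$
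A vertex removed in step $i$ has paid $O(bL2^i)$ in total, and its part $D'$ satisfies $\ln(|D|/|D'|)\ge2^i\ln(1/\beta)$. ∎

### 5.2. Scanwidth, DAG-width and Kelly-width

**Corollary 1.** *Let $H$ be a weakly connected DAG with $n$ vertices, $\ell$ leaves, maximum outdegree $\Delta$ and scanwidth $k$. In polynomial time we can find a tree extension of scanwidth*

*(a) $O((k+\Delta)\log n\log\log n)$;*

*(b) $O((k+\Delta)\log(2\ell)\sqrt{\log n}\,(\log\log n)^5)$, using randomization;*

*(c) $O(k^2\log n\log\log n)$, if $H$ has a single root.*

*In particular, scanwidth has an $O(\log n\log\log n)$-approximation on DAGs of bounded outdegree.*

*Proof.* Let $\Gamma$ be an optimal tree extension. Let $T$ be a set $\Gamma_v$, or a union of subtrees rooted at children of $v$. No arc leaves $T$. At most $k+\Delta$ arcs enter it, since each such arc enters $\Gamma_v$ or has tail $v$. So $\delta(V(H)\setminus T)\le k+\Delta$ in $\widehat H$.

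(a) Given $D$ with $|D|\ge2$, take a lowest $v$ with $|\Gamma_v\cap D|>|D|/2$. Collect the child subtrees of $v$ one by one, and finally $v$ itself. Each step adds at most $|D|/2$ vertices of $D$. At some point the collected set holds between a quarter and three quarters of $D$. Thus $\mathrm{bal}(\widehat H)\le k+\Delta$, and Theorem 4 applies.

(b) List $\Gamma$ in preorder, always visiting a child with the most leaves last. After a vertex $v$, the unlisted vertices form child subtrees of $v$ and of those ancestors at which we did not enter the last child. There are at most $\log_2\ell$ such ancestors, since $\Gamma$ has at most $\ell$ leaves. Thus $\mathrm{cw}(\widehat H)\le(k+\Delta)(1+\log_2\ell)$, and Theorem 3 applies.

(c) For a rooted DAG, the scanwidth is the maximum over its blocks, and solutions for the blocks can be combined [1]. So assume that $H$ has no cut vertex. If $v$ has at least two children in $\Gamma$, then each child subtree receives an arc from a proper ancestor of $v$. Hence $v$ has at most $k$ children. Each child subtree receives at most $k$ arcs, so $\Delta\le k^2$, and (a) applies. ∎

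The short proofs of the last two statements are in Appendix A. The second is a direct consequence of Bonnet's theorem.

**Corollary 2.** *DAG-width and Kelly-width can be approximated within $O(\log n\log\log n)$ in polynomial time.*

**Proposition 1.** *Unless $\mathrm P=\mathrm{NP}$, scanwidth has no polynomial-time constant-factor approximation, even for DAGs of outdegree at most 3.*

## 6. Conclusions

We have shown that minimizing the largest cut of a directed layout is no harder than minimizing the sum of the cuts, up to a factor $O((\log\log n)^4)$. Theorem 1 is used only as a black box, so a better algorithm for the storage-time product would improve all ratios in Theorem 3. Together with the minimax theorem, Theorem 2 also gives a structural statement. Every directed graph has a distribution on its vertices under which every layout has average cut $\Omega(\mathrm{cw}(G)/(\log\log n)^4)$. We do not know whether this loss can be made constant.

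For scanwidth our answer is partial. With bounded outdegree, no constant ratio is possible unless $\mathrm P=\mathrm{NP}$, and ratio $O(\log n\log\log n)$ is achievable. We obtain a ratio close to $\sqrt{\log n}$ only when there are few leaves. With unbounded outdegree, it remains open whether any polylogarithmic ratio is possible. Finally, our constants are large, and the algorithms are not meant to replace the heuristics of [1] in practice.

## Appendix A. Omitted proofs

*Proof of Corollary 2.* We use two facts from [10]. First, a directed path decomposition gives a DAG-decomposition and a Kelly-decomposition whose width is its largest bag size. Second, suppose that $H$ has DAG-width or Kelly-width $t$. Then for every $U\subseteq V(H)$ there is a partition $(S,U_1,U_2)$ of $V(H)$ with $|S|=O(t)$, with no arc from $U_2$ to $U_1$, and with $|U_i\cap U|\le3|U|/4$ for $i=1,2$.

Given $D\subseteq V(H^*)$ with $|D|\ge2$, let $U$ be the set of vertices that have a copy in $D$. Grow a set $X$ from $\emptyset$ as follows. Add the vertices $s^0$ for $s\in S$ one at a time, then all copies of $U_2$, then all copies of $U_1$, and finally the vertices $s^1$ one at a time. Throughout, $\delta(X)\le|S|$. Since $|U|\ge|D|/2$, each step adds at most $7|D|/8$ vertices of $D$. So at some point $|D|/16\le|X\cap D|\le15|D|/16$. Hence $\mathrm{bal}(H^*)=O(t)$. Now apply Theorem 4, Lemma 2 and the first fact. ∎

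*Proof of Proposition 1.* Bonnet [16, Theorem 1] proved that for every fixed $r>1$ it is NP-hard to distinguish cubic graphs of treewidth at most $t$ from those of treewidth above $rt$, where $t$ is part of the input. We can treat components separately, so let $F$ be a connected cubic graph. Form a DAG $H$ by subdividing each edge and directing both halves towards the new vertex.

Treewidth is a lower bound on scanwidth [1], so $\mathrm{tw}(F)\le\mathrm{sw}(H)$. Conversely, we use the tree-layout characterization of treewidth stated in [1]. It gives a rooted tree on $V(F)$ in which adjacent vertices are comparable, and each subtree has at most $\mathrm{tw}(F)$ neighbours outside it. Attach each subdivision vertex as a child of the lower end of its edge. This is a tree extension of $H$ of scanwidth at most $3\,\mathrm{tw}(F)$. A constant ratio for scanwidth would therefore give one for the treewidth of cubic graphs. ∎
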